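\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\Eu}{E^{\rm unc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\nn}{\mathbf n}
\newcommand{\dist}{\operatorname{dist}}

\title{The interaction of macroscopic bodies in quantum mechanics:\\ Screening and Hamaker's law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study two macroscopic bodies, made of quantum electrons and arbitrarily arranged clamped nuclei, which interact across a gap by Coulomb forces. The dispersion energy is the amount by which their ground state energy lies below that of the best uncorrelated state. We show that it is bounded above and below by constant multiples of $\sum|R_\alpha-R_\beta|^{-6}$, summed over pairs of nuclei from different bodies (``Hamaker's law''). The same sum bounds the total force. The constants do not depend on the size of the bodies, and no spectral gap is assumed. As a consequence, the van der Waals attraction of Lieb and Thirring extends from distant molecules to spheres and plates.
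\end{abstract}

\section{Introduction}
This paper asks what screening leaves of the Coulomb interaction between two large pieces of matter.

Two bodies $\Omega_1,\Omega_2$ of size $L$, at distance $r\le L$, contain about $L^3$ charges each. The attractive pair terms between them add up to about $L^5$, and so do the repulsive ones. Molecular mechanics and colloid science take it for granted that these terms cancel. Apart from the classical electrostatics of surface charges, only an attraction proportional to $R^{-6}$ per pair of atoms is supposed to remain. This leads to the energy of Derjaguin and Hamaker [De34, Ha37], a negative multiple of
\begin{equation}\label{V}
\V=\sum_{R_\alpha\in\Omega_1}\ \sum_{R_\beta\in\Omega_2}\frac1{|R_\alpha-R_\beta|^6}.
\end{equation}
The sum is of order $L^2/r^2$ for two flat faces, $L/r$ for two balls, and $1$ when $r$ is comparable to $L$. Lifshitz [Li56] obtained the law for flat faces from macroscopic electrodynamics.

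Capet and Friesecke [CF09] drew attention to the lack of results which quantify screening in many-electron quantum mechanics, particularly for non-periodic nuclei. In a model with classical electrons and hard cores, they proved that the interaction between atoms vanishes to leading order. For the Schr\"odinger equation, the thermodynamic limit [Fe85, HLS09, BL12] determines the energy up to $o(L^3)$, which is far too coarse to see (\ref{V}). Lieb and Thirring [LT86] proved an $R^{-6}$ attraction, but for two fixed molecules whose distance tends to infinity.

Here we treat macroscopic bodies with the many-electron Hamiltonian. Fix bounded domains $\omega_1,\omega_2\subset\R^3$ with smooth boundary, and numbers $z,d,D>0$. Body $j$ occupies a set $\Omega_j$ congruent to $L\omega_j$. Put $\Omega=\Omega_1\cup\Omega_2$ and $r=\dist(\Omega_1,\Omega_2)$. About the nuclei $R_\alpha\in\Omega$ we assume only that
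\begin{itemize}
\item their charges $Z_\alpha$ are positive integers, at most $z$;
\item they have distance at least $d$ from each other and from $\partial\Omega$;
\item every ball of radius $D$ in $\Omega$ contains one of them.
\end{itemize}
So the bodies may be crystals, alloys or glasses. The Hamiltonian
\[
H=\sum_{i=1}^N\Bigl(-\frac12\Delta_i-\sum_\alpha\frac{Z_\alpha}{|x_i-R_\alpha|}\Bigr)+\sum_{i<l}\frac1{|x_i-x_l|}+\sum_{\alpha<\beta}\frac{Z_\alpha Z_\beta}{|R_\alpha-R_\beta|}
\]
acts on antisymmetric functions of $N$ electrons with spin $\frac12$. As in [Fe85, HLS09], we impose Dirichlet conditions on $\partial\Omega$. The state space is then a direct sum, over $N_1+N_2=N$, of tensor products of the $N_j$-electron spaces of the two bodies. On each such sector $H=H_1+H_2+W$, where $W$ is the Coulomb interaction between the bodies.

The system is neutral, $N=Z:=\sum Z_\alpha$. Let $E$ be its ground state energy, and let $E_j$ be that of the neutral body $j$ alone.
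\\[2mm]
{\bf Definition:} $\Eu$ is the minimum of $\av{\Psi,H\Psi}$ over normalized products $\Psi=\Psi_1\otimes\Psi_2$ with $N_1+N_2=Z$. The \emph{dispersion energy} is $\Eu-E$.
\\[2mm]
In a product state each body is fully correlated internally, but sees only the mean charge of the other. Thus $\Eu$ accounts for permanent multipoles, induction and charge transfer.

\begin{theorem}\label{main} (Hamaker's law) There are $c,C,r_0>0$, depending only on $\omega_1,\omega_2,z,d,D$, such that for $r_0\le r\le L$
\[
c\,\V\ \le\ \Eu-E\ \le\ C\,\V .
\]
\end{theorem}
From now on $r_0\le r\le L$, and all constants depend only on these data.

\begin{theorem}\label{force} (Screening) a) In every ground state, the expected total force between the bodies is at most $C\V$ in magnitude.\\
b) If the bodies are convex, then
\[
|E-E_1-E_2|\le C\int_{\partial\Omega_2}\frac{dS(y)}{\dist(y,\Omega_1)} .
\]
\end{theorem}

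\begin{corollary}\label{attr} (Universal attraction) a) If $\Omega_2$ is a ball, the average of $E-E_1-E_2$ over the rotations of body 2 about its centre is at most $-c\V$.\\
b) Let the bodies lie on opposite sides of a slab of width $r$, and let their boundaries contain two opposite discs of radius $L$ in its faces. If $L\ge Cr^2$, then after a suitable shift of body 2 along the slab, by at most $Cr^2$,
\[
E-E_1-E_2\le -c\,L^2/r^2 .
\]
\end{corollary}

Physically, the bound in Theorem \ref{force} b) is the energy of a capacitor at a voltage of order one. Such a term is expected when the bodies have different work functions. For flat faces it is of order $L^2/r$ and exceeds $\V$, which is why Theorem \ref{main} compares $E$ with $\Eu$. Theorem \ref{main} then says that the Hamaker constants of all bulk materials in our class, metals or insulators, lie between two fixed positive numbers. It resolves energies of order one against a total of order $L^3$.

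We do not obtain Lifshitz' value of the constant, nor that the ratio $(\Eu-E)/\V$ has a limit. We also keep the walls, which exclude tunnelling across the gap.

We now compare with earlier work. The theorem of [LT86] is the analogue of Corollary \ref{attr} a) for fixed molecules. Asymptotic formulae for distant atoms were proved in [MS80, AS17]. They rest on multipole expansions and on an isolated ground state energy, and neither is available when $r\le L\to\infty$. The interaction of a molecule with a plate, the plate being described by image charges, is treated in [ABH20]. Conducting slabs at positive temperature were analyzed by Mayer expansions in [BM08]. Pair summation is predicted to fail for thin metallic wires and sheets [DWR06], so some bulk assumption is natural. We are not aware of an earlier derivation of either inequality in Theorem \ref{main} for macroscopic bodies.

Both halves of the proof count collective modes. The gap can be covered by about $\V$ cubes whose size is the local width of the gap, and each cube contributes an energy of order one. In one direction we localize the long-wavelength charge fluctuations. This removes the correlation between the bodies, as conditioning does in mean-field theory [BH16]. In the other direction we displace the electrons of one body according to the instantaneous field of the other. The idea of correlated displacements comes from [LT86], and our use of sum rules is in the spirit of [PS91]. The new point is to do this for many modes at once, with errors controlled mode by mode.

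Both halves need auxiliary local bounds which are uniform in $L$. We obtain them by adding and removing electrons. Removal with a weight goes back to Benguria and Lieb, see [Lie84]. Potential bounds for classical gases based on moving single particles appear in [Th25, CH25]. A uniform bound on the excess charge of quantum molecules is given in [Op26]; we do not use it.

Section 2 contains the local bounds. In Section 3 we prove Theorem \ref{force} and deduce Corollary \ref{attr} from Theorem \ref{main}, which is proved in Section 4. An appendix supplies the basic inequality for the potential.

\section{Analysis of the minimizers}
We take $r_0$ large and write $j'$ for the index different from $j$. Let $q_j$ be the signed measure of the point charges of body $j$, and $V_j=q_j*|\cdot|^{-1}$. Fix a smooth radial probability density $\eta$ supported in $B_a$, where $a=\min\{1,d/4\}$. Put
\[
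\Phi_j=\eta*V_j,\qquad \Phi=\Phi_1+\Phi_2,\qquad f=\eta*(q_1+q_2),\qquad n_t(y)=\#\{i:|x_i-y|\le t\}.
\]
These are functions of the electron positions, and $-\Delta\Phi=4\pi f$. We have
\begin{equation}\label{grad}
\sum_i|\nabla_i\Phi(y)|^2\le C\int\frac{n_1(x)}{(1+|x-y|)^4}\,dx .
\end{equation}

By Newton's theorem, $S=|\cdot|^{-1}-\eta*\eta*|\cdot|^{-1}$ is nonnegative and supported in $B_2$. Up to a constant, the potential energy of charges $e_k$ at points $w_k$ equals
\begin{equation}\label{ewald}
\sum_{k<l}e_ke_l\,S(w_k-w_l)+J(f),\qquad J(f)=\frac12\iint\frac{f(x)f(y)}{|x-y|}\,dx\,dy .
\end{equation}
We shall often use the localization formula
\begin{equation}\label{ims}
\sum_k g_kHg_k=H+\frac12\sum_k|\nabla g_k|^2\qquad\mbox{if }\sum_kg_k^2=1 .
\end{equation}
A convenient building block is $\zeta(t)=\cos(\pi t/2)1_{|t|\le1}$, for which $\sum_{k\in\mathbb Z}\zeta(t-k)^2=1$.

We treat two minimization problems together. The \emph{admissible} functions are either all form domain functions lying in a single sector, or all products among them. Both classes are stable under multiplication by bounded symmetric Lipschitz functions of the electrons of one body. Let $\cE_N$ be the lowest energy of a normalized admissible function of $N$ electrons. It is attained, by compactness. Put $\cH=H-\cE_N+1$. We write $A\preceq B$ if the inequality of quadratic forms holds on admissible functions.

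Electron $i$ feels the potential $\eta*\Phi+\sum_\alpha Z_\alpha S(\cdot-R_\alpha)-\sum_{l\ne i}S(\cdot-x_l)$, plus a constant. The middle term is uniformly locally in $L^2$, hence at most $-\frac14\Delta+C$. So if $\Psi$ is admissible in the other variables for each position and spin of electron $i$, then
\begin{equation}\label{remove}
\av{\Psi,(H-\cE_{N-1})\Psi}\ge\frac14\|\nabla_i\Psi\|^2+\Bigl\langle\Psi,\Bigl(\sum_{l\ne i}S(x_i-x_l)-(\eta*\Phi)(x_i)-C\Bigr)\Psi\Bigr\rangle .
\end{equation}

\begin{proposition}\label{apriori} (States of low energy) For both classes, and also for a single body, $\cE_N\ge\cE_Z-C|N-Z|$ for all $N$. For $N=Z$ and all $y\in\R^3$,
\[
\pm\Phi(y)\preceq C\cH,\qquad n_1(y)\preceq C\cH .
\]
\end{proposition}
The proof is given in the appendix.

Let $\Psi_1\otimes\Psi_2$ be a minimizer for $\Eu$. Denote by $\rho_j$ the electron density of $\Psi_j$, and put $\delta V_j=V_j-\av{V_j}$ and $\delta q_j=q_j-\av{q_j}$. Then $\Psi_j$ is a ground state of $H_j+\int\av{V_{j'}}dq_j$. Let $K_j$ be this operator minus its ground state energy. We have
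\begin{equation}\label{split}
H-\Eu=K_1+K_2+\int\delta V_1\,d(\delta q_2),\qquad K_j\ge0,\qquad K_j\Psi_j=0 .
\end{equation}

\begin{lemma}\label{local} a) In a ground state of the pair, or of a single neutral body, $\av{\Phi(y)^2}+\av{n_1(y)}\le C$ for all $y$.\\
b) In $\Psi=\Psi_1\otimes\Psi_2$, with $\tilde\Phi_j=\Phi_j+\av{\Phi_{j'}}$, we have $\av{\tilde\Phi_j(y)^2}+\av{n_1(y)^2}\le C$ and
\[
\sum_i\int_{|x_i-y|\le1}\Bigl(|\nabla_i\Psi|^2+\sum_{l\ne i}S(x_i-x_l)|\Psi|^2\Bigr)\le C .
\]
c) $\int_{B_b(R_\alpha)}\rho_j\le Cb^2$ for $b\le1$. There is a constant $D'$ such that $\int_B\rho_j\ge1$ for every ball $B\subset\Omega_j$ of radius $D'$.
\end{lemma}
{\bf Proof} For a) we use Herbst's argument (see [Le01]). Let $\av\cdot_t$ be the expectation in the normalization of $e^{t\Phi(y)/2}\Psi$. By the eigenvalue equation, (\ref{grad}) and Proposition \ref{apriori},
\[
\av\cH_t=1+\frac{t^2}8\Bigl\langle\sum_i|\nabla_i\Phi(y)|^2\Bigr\rangle_t\le1+Ct^2\av\cH_t .
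\]
Hence $\av\cH_t\le2$ for $|t|\le c$. Therefore $\frac d{dt}\log\av{e^{t\Phi(y)}}=\av{\Phi(y)}_t$ is bounded for such $t$, which gives a).

For b), multiply only $\Psi_j$ by $e^{t\Phi_j(y)/2}$. The last term in (\ref{split}) still has mean zero, so the same argument bounds $\av{e^{t\tilde\Phi_j(y)}}$. Testing Poisson's equation with a cutoff function gives $n_1(y)\le C+C\int_{B_3(y)}|\tilde\Phi_j|$ near $\Omega_j$. This bounds $\av{n_1(y)^2}$.

Next let $\chi$ be a cutoff equal to $1$ on $B_1(y)$ and supported in $B_2(y)$. By (\ref{split}),
\[
\av{\chi(x_i)\Psi,(H-\Eu)\chi(x_i)\Psi}=\tfrac12\av{|\nabla\chi(x_i)|^2}.
\]
Apply (\ref{remove}) to $\chi(x_i)\Psi$, use $\cE_{Z-1}\ge\cE_Z-C$, and sum over $i$. Integration over the other body turns $\Phi$ into $\tilde\Phi_j$, so the moment bounds finish the proof of b).

The first claim in c) now follows from Hardy's inequality. For the second, let $\varphi$ be a cutoff on the scale $D'$, supported well inside $B$. Then $\int\varphi\av f=-\frac1{4\pi}\int\av\Phi\Delta\varphi=O(D')$, whereas the nuclei contribute at least $cD'^3$ to the left side. \hfill$\Box$

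\section{Screening and attraction}
Write $s_j=\dist(\cdot,\Omega_j)$ and $s=s_1+s_2\ge r$. The symbol $\asymp$ means equality up to constant factors.

\begin{lemma}\label{geo} a) $\V\asymp\int_{\Omega_1}s_2^{-3}\asymp\int_{\Omega_2}s_1^{-3}\asymp\int_{\partial\Omega_2}s_1^{-2}\,dS$.\\
b) There are a smooth compactly supported $\chi$, equal to $1$ on the unit neighbourhood of $\Omega_1$ and to $0$ on that of $\Omega_2$, and at most $C\V$ cubes $Q_\iota$ covering the support of $\nabla\chi$, with the following properties. The side $\ell_\iota\ge cr$ of $Q_\iota$ is at most $\frac1{10}\dist(Q_\iota,\Omega)$. There are $\varphi_\iota\in C_0^\infty(Q_\iota)$ with sum $1$ on the support of $\nabla\chi$. On $Q_\iota$, the derivatives of order $k$ of $\chi$ and $\varphi_\iota$ are $O(\ell_\iota^{-k})$.
\end{lemma}
{\bf Proof} Both bodies satisfy an interior ball condition with radius $cL$. Hence every point of $\Omega$ is within $2D$ of a nucleus, and $\V\asymp\int_{\Omega_1}\int_{\Omega_2}|x-y|^{-6}$. For the same reason the inner integral is $\asymp s_2(x)^{-3}$, and likewise with the indices exchanged. If $x\in\Omega_2$ has a nearest boundary point $y$ at distance $t$, then
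\[
(s_1(y)+t)/3\le\max\{t,s_1(y)-t\}\le s_1(x)\le s_1(y)+t .
\]
The Jacobian of $(y,t)\mapsto x$ is bounded, and it is bounded below for $t\le cL$. Integration over $t$ gives a).

For b), take a Whitney partition of unity $\{\varphi_\iota\}$ on $\R^3$, with cubes of centre $c_\iota$ and side $\ell_\iota=10^{-3}s(c_\iota)$. Let $\chi$ be the sum of those $\varphi_\iota$ with $s_1(c_\iota)\le s(c_\iota)/3$. It is supported within $CL$ of $\Omega_1$. Keep the cubes that meet the support of $\nabla\chi$. On them $\frac14\le s_1/s\le\frac25$. Next to the point of $\partial\Omega_1$ nearest to $c_\iota$, the set $\Omega_1$ contains a ball of radius $c\ell_\iota$ on which $s_2\asymp\ell_\iota$. These balls have bounded overlap, and each contributes at least $c$ to $\int_{\Omega_1}s_2^{-3}$. \hfill$\Box$
\\[2mm]
{\bf Proof of Theorem \ref{force}} Smearing the charges does not change the force between the bodies, and a body exerts no net force on itself. So the force on body 1 is $-\int\chi f\nabla\Phi$. Since
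\[
4\pi f\nabla\Phi=-\operatorname{div}\bigl(\nabla\Phi\otimes\nabla\Phi-\tfrac12|\nabla\Phi|^2I\bigr),
\]
its magnitude is at most $C\int|\nabla\chi||\nabla\Phi|^2$. The function $\Phi$ is harmonic on the double of $Q_\iota$, so $\av{|\nabla\Phi|^2}\le C\ell_\iota^{-2}$ on $Q_\iota$ by Lemma \ref{local} a). Each cube thus contributes at most $C$, which proves a).

For b), translate body 2 along the common normal by $t\in[0,L-r]$. The distance from $\Omega_1$ of a point $y$ of body 2 becomes at least $(s_1(y)+t)/3$. The energy is Lipschitz in $t$, and its derivative is almost everywhere a component of the force. By a) and Lemma \ref{geo} a), it changes by at most $C\int_{\partial\Omega_2}s_1^{-1}dS$. As this integral is at least $cL$, it remains to prove $|E-E_1-E_2|\le CL$ when $r=L$.

In that case take cutoffs $\chi_j$ around $\Omega_j$, on the scale $L$, whose supports are $L/2$ apart. Then
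\[
W=\frac1{16\pi^2}\iint\Phi(x)\Phi(y)\,\Delta_x\Delta_y\frac{\chi_1(x)\chi_2(y)}{|x-y|},\qquad q_j(\R^3)=-\frac1{4\pi}\int\Phi\,\Delta\chi_j .
\]
In a ground state both quantities are $O(L)$. Proposition \ref{apriori} for single bodies then gives $E\ge E_1+E_2-CL$. The product of the isolated ground states gives the reverse inequality, by the same formula for $W$ with $\Phi_1(x)\Phi_2(y)$ in place of $\Phi(x)\Phi(y)$. \hfill$\Box$
\\[2mm]
{\bf Proof of Corollary \ref{attr}} Let $I$ be the Coulomb interaction of the mean charges of the two isolated neutral ground states. Theorem \ref{main} gives
\[
E-E_1-E_2\le I-c\V .
\]
In case a) the average of $I$ vanishes by Newton's theorem, and rotations change $\V$ only by a bounded factor.

In case b) let $\phi_j$ be the two mean potentials on the midplane of the slab. They are bounded by Lemma \ref{local} a). By neutrality they are $O(L^2/|x|^2)$ for $|x|\ge CL$, so $\|\phi_j\|_2\le CL$. Green's formula gives $I=\frac1{2\pi}\int\phi_1\sqrt{-\Delta}\,\phi_2$. Average over shifts with a smooth density supported in a disc of radius $\ell\le L/2$. The resulting Fourier multiplier is at most $C/\ell$, so the average of $I$ is at most $CL^2/\ell$. Meanwhile $\V\ge cL^2/r^2$. Take for $\ell$ a large multiple of $r^2$. \hfill$\Box$

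\section{The dispersion energy}
We now prove Theorem \ref{main}. It consists of a lower bound (i) $E\ge\Eu-C\V$ and an upper bound (ii) $E\le\Eu-c\V$.

\subsection{Proof of the lower bound (i)}
First we write $W$ as a sum of products. For $x\in\Omega_1$ and $y\in\Omega_2$, Green's formula and Lemma \ref{geo} b) give
\[
\frac1{|x-y|}=\sum_\iota\int u_{\iota,x}(w)\,v_{\iota,y}(w)\,dw,
\]
where
\[
u_{\iota,x}(w)=\frac{\tilde\varphi_\iota(w)}{|w-x|},\qquad
v_{\iota,y}=-\frac{\varphi_\iota}{4\pi}\,(2\nabla\chi\cdot\nabla+\Delta\chi)\frac1{|\cdot-y|}.
\]
Here $\tilde\varphi_\iota$ is a cutoff equal to $1$ on $Q_\iota$ and supported in the doubled cube. Expand in the real orthonormal Fourier basis $e_{\iota m}$, $m\in\mathbb Z^3$, of that cube. Put
\[
g_{\iota m,1}(x)=\ell_\iota^{-1}\int u_{\iota,x}e_{\iota m},\qquad g_{\iota m,2}(y)=\ell_\iota\int v_{\iota,y}e_{\iota m},\qquad A_{\iota m,j}=\int g_{\iota m,j}\,dq_j .
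\]
Then $W=\sum_{\iota,m}A_{\iota m,1}A_{\iota m,2}$, uniformly in the electron positions. The functions $u$ and $v$ are smooth on the scale $\ell_\iota$, so
\[
|\nabla g_{\iota m,j}(x)|\le C(1+|m|)^{-4}\,\ell_\iota^{1/2}\,|x-c_\iota|^{-2}\qquad(x\in\Omega_j).
\]

Let $\Psi$ be a ground state lying in one sector. By Lemma \ref{local} a),
\[
\av{|\nabla A_{\iota m,j}|^2}\le C(1+|m|)^{-8}.
\]
Put $\sigma_m=(1+|m|)^{-2}$. Localize $\Psi$ with the products, over all $\iota$, $j$ and $|m|\le M$, of the partitions $\zeta(A_{\iota m,j}/\sigma_m-k)$, $k\in\mathbb Z$. By (\ref{ims}), the mean energy of the pieces exceeds $E$ by at most $C\sum_{\iota,m}(1+|m|)^{-4}\le C\V$.

Replace each normalized piece by the tensor product of its two reduced density matrices. This is a mixture of product states, so its energy is at least $\Eu$. The replacement leaves $\av{H_1+H_2}$ unchanged. It changes $\av W$ by the sum of the covariances of $A_{\iota m,1}$ and $A_{\iota m,2}$. For $|m|\le M$ both variables are confined to intervals of length $2\sigma_m$, so their covariance is at most $\sigma_m^2$ in magnitude. These terms sum to at most $C\V$. The other terms tend to zero uniformly as $M\to\infty$. This proves (i).

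\subsection{Proof of the upper bound (ii)}
We start from the minimizer $\Psi_1\otimes\Psi_2$ of Section 2 and lower its energy.
\\[2mm]
{\bf Step 1} {\it Choice of pairs of surface points}\\[1mm]
Choose a maximal family of points $y_{k,2}\in\partial\Omega_2$ such that the balls $B_{r_k/10}(y_{k,2})$ are disjoint, where $r_k=s_1(y_{k,2})$. Begin with a point for which $r_1=r$. The balls of radius $r_k/4$ cover $\partial\Omega_2$, and each contributes at most $C$ to $\int_{\partial\Omega_2}s_1^{-2}dS$. So there are at least $c\V$ points.

Let $y_{k,1}\in\partial\Omega_1$ be nearest to $y_{k,2}$, and let $\nn_{k,j}$ be the outer normals at these points. Then $y_{k,2}-y_{k,1}=r_k\nn_{k,1}$. The two interior tangent balls, of radius $\kappa L$ say, are disjoint. This gives $|\nn_{k,1}-\nn_{k,2}|\ge2-r_k/(\kappa L)$. Hence
\begin{equation}\label{normals}
\nn_{k,1}\cdot\nn_{k,2}\le-\tfrac12
\end{equation}
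whenever $r_k\le\kappa L/4$. It also holds for $k=1$, where the normals are opposite. Discard all other indices; there are at most $C$ of them. We are left with $m\ge c\V$ pairs, all with $r_k\le L$.
\\[2mm]
{\bf Step 2} {\it Displacement fields and their coupling}\\[1mm]
Let $\delta$ and $b\le d/4$ be small; in this step the constants do not depend on them. Put $w=\delta r_k$, $\ell=\delta w$ and $v=w^2\ell$. We take $r_0$ so large that $\ell\gg D'$. Let $h$ be smooth and nonincreasing, equal to $1$ on $[0,\frac14]$ and to $0$ on $[1,\infty)$. For $x\in\Omega_j$ near the boundary, let $\pi(x)$ be the nearest boundary point and $t(x)$ its distance from $x$. Define
\[
F(x)=\ell\,h\bigl(|\pi(x)-y_{k,j}|/w\bigr)\,h\bigl(t(x)/\ell\bigr).
\]
Then $\nabla F$ is tangent to $\partial\Omega_j$. On its support, $\nabla F=\psi\,\nn_{k,j}+O(\delta)$, where $\psi=h(|\pi-y_{k,j}|/w)\,|h'(t/\ell)|\ge0$. By Lemma \ref{local}, $\int\rho_j\psi\asymp v$.

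We make $F$ constant near the nuclei. Let $\chi_\alpha$ be a cutoff on the scale $b$, equal to $1$ on $B_{b/2}(R_\alpha)$ and supported in $B_b(R_\alpha)$. Put
\[
\tilde F=F-\sum_\alpha\chi_\alpha\,(F-F(R_\alpha)).
\]
Then $|\nabla\tilde F|\le C$, and $\int\rho_j|\nabla\tilde F-\nabla F|\le Cb^2v$ by Lemma \ref{local} c). Therefore
\[
\int\rho_j\nabla\tilde F=\Bigl(\int\rho_j\psi\Bigr)\nn_{k,j}+O\bigl((\delta+b^2)v\bigr),\qquad \int\rho_j|\nabla\tilde F|\le Cv .
\]

Set $\xi_{k,j}=r_k^{-3/2}\nabla\tilde F$. For $x$ and $y$ in the supports of $\xi_{k,1}$ and $\xi_{k,2}$,
\[
\nabla_x\nabla_y|x-y|^{-1}=r_k^{-3}\bigl(I-3\,\nn_{k,1}\otimes\nn_{k,1}+O(\delta)\bigr).
\]
With (\ref{normals}), the integral below is at least $r_k^{-6}v^2(c-C\delta-Cb^2)$, and $r_k^{-6}v^2=\delta^8$. We fix $\delta$ and $b$ small enough. With a new constant $c$,
\begin{equation}\label{coupling}
\iint\rho_1(x)\rho_2(y)\;\xi_{k,1}(x)\cdot\Bigl(\nabla_x\nabla_y\frac1{|x-y|}\Bigr)\xi_{k,2}(y)\,dx\,dy\ \ge\ c .
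\end{equation}
Each $\xi_{k,j}$ is a gradient, is tangent to the wall, vanishes near the nuclei, and is supported in $B_{r_k/20}(y_{k,j})$. It is $O(r_k^{-3/2})$ together with its derivatives.
\\[2mm]
{\bf Step 3} {\it Energy of a displacement}\\[1mm]
Let $\xi=\sum_k\lambda_k\xi_{k,2}$ and $j=2$, or let $\xi=\lambda_k\xi_{k,1}$ for a single $k$ and $j=1$. The flow $T_t$ of $\xi$ preserves $\Omega_j$. Transport of the electrons along it is the unitary group $e^{-tG}$, where
\[
G=\sum_i\bigl(\xi(x_i)\cdot\nabla_i+\tfrac12\operatorname{div}\xi(x_i)\bigr).
\]
We claim that, if all $|\lambda_k|\le1$,
\begin{equation}\label{stiff}
\av{e^{-G}\Psi_j,K_je^{-G}\Psi_j}\le C\sum_k\lambda_k^2 .
\end{equation}

Let $e(t)=\av{e^{-tG}\Psi_j,K_je^{-tG}\Psi_j}$. Since $e\ge0=e(0)$, it suffices to bound the second difference $e(1)+e(-1)-2e(0)$. Put
\[
u=\sum_k|\lambda_k|\,r_k^{-3/2}\,1_{B_{r_k/10}(y_{k,j})},\qquad\mbox{so that}\quad\int u^2\le C\sum_k\lambda_k^2 .
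\]
For $|t|\le1$, the map $T_t$ and its spatial derivatives have first $t$-derivatives $O(u)$ and second $t$-derivatives $O(u^2)$. We change variables by $T_t$ and use (\ref{ewald}).

The kinetic energy becomes
\[
\frac12\sum_i\int\Bigl|DT_t(x_i)^{-\top}\Bigl(\nabla_i\Psi_j-\tfrac12\Psi_j\nabla\log\det DT_t(x_i)\Bigr)\Bigr|^2 .
\]
Its second derivative is at most $C\sum_i\int u(x_i)^2(|\nabla_i\Psi_j|^2+|\Psi_j|^2)$.

The short-range attraction is smooth on the support of $\xi$, so it contributes at most $C\av{\sum_iu(x_i)^2}$. For the short-range repulsion, the vector $p=T_tx-T_tx'$ satisfies $|\dot p|\le Cu(x)|p|$ and $|\ddot p|\le Cu(x)^2|p|$ when $|x-x'|\le3$. Hence
\[
|\partial_t^2S(p)|\le Cu(x)^2\bigl(S(x-x')+1_{|x-x'|\le3}\bigr).
\]

Finally, let $f_t$ be the smeared charge of body $j$ after the displacement. The long-range energy, including the mean field of the other body, changes by exactly
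\[
\int\tilde\Phi_j\,(f_t-f_0)+J(f_t-f_0).
\]
We have $|f_1+f_{-1}-2f_0|\le Cu^2n_2$. Also $f_t-f_0=\operatorname{div}P$, where
\[
P=\sum_i\int_0^t\xi(T_\tau x_i)\,\eta(\cdot-T_\tau x_i)\,d\tau,\qquad |P|\le Cun_2 .
\]
Thus $J(f_t-f_0)\le2\pi\int|P|^2\le C\int u^2n_2^2$. By Lemma \ref{local} b), all these contributions are at most $C\int u^2$ in expectation. This proves (\ref{stiff}).

Next we claim that, for arbitrary real $\lambda_k$,
\begin{equation}\label{current}
\av{\Psi_j,G\Psi_j}=0,\qquad\|G\Psi_j\|^2\le C\sum_k\lambda_k^2 .
\end{equation}
Write $\xi=\nabla g$ and $A=\sum_ig(x_i)$. Then $K_jA\Psi_j=-G\Psi_j$, which gives the first claim. Moreover $\av{A\Psi_j,K_jA\Psi_j}=\frac12\int\rho_j|\xi|^2\le C\sum\lambda_k^2$. The quotients $(\Psi_j-e^{-tG}\Psi_j)/t$ converge in $L^2$ to $G\Psi_j$. By (\ref{stiff}) and lower semicontinuity, $G\Psi_j$ lies in the form domain and $\av{G\Psi_j,K_jG\Psi_j}\le C\sum\lambda_k^2$. The Cauchy--Schwarz inequality for the form $K_j$, applied to $\|G\Psi_j\|^2=-\av{G\Psi_j,K_jA\Psi_j}$, gives the second claim.
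\\[2mm]
{\bf Step 4} {\it Zero-point fluctuations of the field}\\[1mm]
Let $G_{k,j}$ be the generator belonging to $\xi_{k,j}$. Define the following function of the electrons of body 1:
\[
Y_k=\int\rho_2\,\xi_{k,2}\cdot\nabla\delta V_1 .
\]
Since $\int\rho_2|\xi_{k,2}|\le Cr_k^{3/2}$, we have $|\nabla_iY_k|\le Cr_k^{3/2}|x_i-y_{k,2}|^{-3}$. All $x_i\in\Omega_1$ are at distance at least $r_k$ from $y_{k,2}$, so
\begin{equation}\label{gradY}
\av{|\nabla Y_k|^2}\le C .
\end{equation}

Put $\Theta_k=\sum_i\xi_{k,1}(x_i)\cdot\nabla_iY_k$. By (\ref{coupling}), $|\av{\Theta_k}|\ge c$. Also $|\Theta_k|\le Cr_k^{-3}n_{r_k/10}(y_{k,1})$, so $\av{\Theta_k^2}\le C$. Integration by parts gives
\[
\av{(1-\tanh^2Y_k)\,\Theta_k}=-2\operatorname{Re}\av{\tanh Y_k\,\Psi_1,G_{k,1}\Psi_1}.
\]
With (\ref{current}) this yields $c\le C\av{\tanh^2Y_k}^{1/2}$. Consequently
\begin{equation}\label{fluct}
\av{Y_k\tanh Y_k}\ge\av{\tanh^2Y_k}\ge c .
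\end{equation}
{\bf Step 5} {\it The correlated state}\\[1mm]
Let $X_j$ denote the variables of body $j$. For $0<\eps\le1$ put $\lambda_k(X_1)=\eps\tanh Y_k$ and
\[
\Psi(X_1,X_2)=\Psi_1(X_1)\,\bigl(U(X_1)\Psi_2\bigr)(X_2),\qquad U=\exp\Bigl(-\sum_k\lambda_kG_{k,2}\Bigr).
\]
This function is normalized, antisymmetric in each body, and in the form domain. We estimate the three terms of (\ref{split}).

By (\ref{stiff}), $\av{\Psi,K_2\Psi}\le C\eps^2m$.

The fields $\xi_{k,2}$ have disjoint supports, so their flows commute, and
\[
\nabla_{X_1}U\Psi_2=-U\sum_k(\nabla\lambda_k)\,G_{k,2}\Psi_2 .
\]
The cross term in the kinetic energy of body 1 vanishes by the first part of (\ref{current}). Its second part and (\ref{gradY}) give
\[
\av{\Psi,K_1\Psi}\le C\sum_k\av{|\nabla\lambda_k|^2}\le C\eps^2m .
\]

For fixed $X_1$, the mean of the last term in (\ref{split}) is $-\int\rho_2\,(\delta V_1\circ T_1-\delta V_1)$. By Taylor's formula it equals $-\sum_k\lambda_kY_k$, up to an error
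\[
C\eps^2\sum_k\ \sup_{B_{r_k/10}(y_{k,2})}\bigl(|\nabla\delta V_1|+|\nabla^2\delta V_1|\bigr).
\]
On $B_{r_k/2}(y_{k,2})$ the function $\delta V_1$ is harmonic and equals $\tilde\Phi_1-\av{\tilde\Phi_1}$. By Lemma \ref{local} b), the expected error is at most $C\eps^2m$.

Adding the three terms and using (\ref{fluct}), we obtain
\[
E-\Eu\le(C\eps^2-c\eps)\,m .
\]
Choose $\eps$ small. Since $m\ge c\V$, this proves (ii), and with it Theorem \ref{main}. \hfill$\Box$

\section*{Appendix: The potential in states of low energy}
We prove Proposition \ref{apriori}. Every partition of unity used below preserves admissibility. In particular, electrons within a bounded distance of a given point belong to one body. Let $\Sigma$ be the union of the closed balls of radius $a$ around the nuclei. Outside $\Sigma$ the function $\Phi$ is subharmonic, and it vanishes at infinity.
\\[2mm]
{\bf Lemma A1} {\it For all $N$, $x\in\Sigma$ and $0<\eps\le a$,}
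\[
\Phi(x)\preceq H-\cE_{N+1}+C\bigl(\eps^{-2}+\eps\,n_2(x)\bigr).
\]
{\bf Proof} Let $|x-R_\alpha|\le a$ and $|y-x|<a$, with $y\ne R_\alpha$. Put $V=V_1+V_2$ and $\ell=\min\{\eps,\min_i|x_i-y|\}$.

Suppose first that $\Psi$ vanishes where $\ell<b$, for some $b\le\eps$. Add an electron in the Dirichlet ground state of $B_b(y)\subset\Omega$. The terms of the antisymmetrized product have disjoint supports. By Newton's theorem, the new electron sees a mean potential of at least $V(y)-z/|y-R_\alpha|$. So on such $\Psi$,
\[
V(y)\le H-\cE_{N+1}+Cb^{-2}+z/|y-R_\alpha| .
\]

For general $\Psi$ use the partition $\zeta(\log_2(\eps/\ell)-k)$, $k\ge0$, with $b=2^{-k-1}\eps$. The localization error is at most $C\ell^{-2}$, which has finite expectation by Hardy's inequality. Hence the last inequality holds for all admissible functions, with $\ell$ in place of $b$. Integrate it against $\eta(y-x)\,dy$, and note that $\int\eta(y-x)\ell^{-2}dy\le\eps^{-2}+C\eps n_2(x)$. \hfill$\Box$
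\\[2mm]
{\bf Lemma A2} {\it Let $\mu,\beta\ge0$ satisfy $\cE_{N+1}\ge\cE_N-\mu$ and, if $N\ge1$, $\cE_{N-1}\ge\cE_N+\mu-\beta$. Then for all $y$,
\[
n_1(y)\preceq C(1+\beta)\cH,\qquad\pm\Phi(y)\preceq C(1+\mu+\beta)\cH .
\]
If $\mu\ge C(1+\beta)$, then $\av{\Phi(y)}\ge0$ in every minimizer.}
\\[2mm]
{\bf Proof} Let $\nu\le N$ be the least constant with $n_1(y)\preceq\nu\cH$ for all $y$. Put
\[
\Lambda=\eps^{-2}+\beta+\eps\nu,\qquad U=\Phi-\mu,\qquad\tau=\sum_i\eta(\cdot-x_i).
\]
Then $4\pi\tau-C\le\Delta U\le4\pi\tau$. Until $\eps$ is fixed, the constants do not depend on it.
\\[1mm]
{\it Upper bound on the potential.} Let $x\in\Sigma$. Use the partition $\zeta(\eps\Phi_1(x)-k)\,\zeta(\eps\Phi_2(x)-l)$. By (\ref{grad}), its localization error is $\preceq C\eps^2\nu\cH$. On each piece, either $U(x)\ge0$ throughout or $U_+(x)\le4/\eps$ throughout. Lemma A1, applied to the pieces of the first kind, gives
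\begin{equation}\label{plus}
U_+(x)\preceq C\Lambda\cH .
\end{equation}
Since $\mu\ge0$, at any other point $U_+$ is at most its integral against the harmonic measure of $\Sigma$. That measure has mass at most one and does not depend on the electrons. So (\ref{plus}) holds for all $x\in\R^3$.
\\[1mm]
{\it Lower bound near an electron.} We show that if $\Psi$ is admissible and vanishes where $n_2(y)=0$, then
\begin{equation}\label{near}
\av{\Psi,(n_2(y)+U_-(y))\Psi}\le C\Lambda\av{\Psi,\cH\Psi}.
\end{equation}
Let $\sigma=\eta*1_{B_9}/|B_9|$ and $\gamma=(\eta-\sigma)*(4\pi|\cdot|)^{-1}$. By Newton's theorem, $\gamma$ is bounded, nonnegative, supported in $B_{10}$, and at least $c$ on $B_8$. For $|x_i-y|\le3$ we have
\begin{gather*}
(\sigma*U-\eta*U)(x_i)=(\gamma*\Delta U)(x_i)\ge c\,n_2(y)-C,\\
(\sigma*U)(x_i)\le C\int_{B_{13}(y)}U_+-c\int_{B_1(y)}U_- .
\end{gather*}
Moreover $U(y)\ge(\eta*U)(y)-Cn_2(y)$. Together these give
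\begin{equation}\label{mv}
c\,\bigl(n_2(y)+U_-(y)\bigr)\le-(\eta*U)(x_i)+C+C\int_{B_{13}(y)}U_+ .
\end{equation}

Let $\chi$ be $1$-Lipschitz, equal to $1$ on $B_2(y)$ and to $0$ outside $B_3(y)$. Put $A=\sum_l\chi(x_l)^4$, so that $A\ge1$ where $\Psi\ne0$, and put $g_i=\chi(x_i)^2A^{-1/2}$. Then $\sum g_i^2=1$ there, and by the Cauchy--Schwarz inequality
\[
\sum_i|\nabla g_i|^2\le\frac4A\sum_l\chi(x_l)^2\le4n_3(y)^{1/2}\le C\bigl(\eps^{-1}+\eps n_3(y)\bigr).
\]
Apply (\ref{remove}) to each $g_i\Psi$ and sum, using (\ref{ims}) and the hypothesis on $\cE_{N-1}$. The result is
\[
-\sum_i\av{\Psi,g_i^2\,(\eta*U)(x_i)\Psi}\le C\Lambda\av{\Psi,\cH\Psi}.
\]
Now (\ref{near}) follows from (\ref{mv}) and (\ref{plus}).
\\[1mm]
{\it The density.} Put $\vartheta_y=\frac\pi2\min\{1,(2-\min_i|x_i-y|)_+\}$. Then $\sin\vartheta_y=1$ where $n_1(y)\ge1$, and $\sin\vartheta_y=0$ where $n_2(y)=0$. Also $|\nabla\vartheta_y|^2\le C\,1_{n_2(y)\ge1}$. Applying (\ref{near}) to $\sin\vartheta_y\,\Psi$ and using (\ref{ims}), we get $\nu\le C\Lambda$. Fix $\eps$ so small that the term $\eps\nu$ is absorbed. Then $\nu+\Lambda\le C(1+\beta)$.
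\\[1mm]
{\it Lower bound everywhere.} We search for an electron with a random walk. The kernel $p(x)=e^{-|x|}/(4\pi|x|)$ of $(1-\Delta)^{-1}$ is a probability density, and $\Phi\ge p*(\Phi-4\pi\tau)$. Let $y_0=y,y_1,\dots$ be the walk with step law $p$, independent of the electrons, and let $\mathbb E$ be its expectation. Put
\[
h_k=\prod_{l=1}^k\cos\vartheta_{y_l},\qquad g_k=h_{k-1}\sin\vartheta_{y_k}.
\]
Since $\tau(y_k)\cos\vartheta_{y_k}=0$, iteration gives
\begin{equation}\label{walk}
\Phi(y)\ge\mathbb E\Bigl[\sum_{k=1}^Tg_k^2\,(\Phi-4\pi\tau)(y_k)+h_T^2\,\Phi(y_T)\Bigr].
\end{equation}
The last term tends to zero uniformly as $T\to\infty$, because all charges lie in a bounded set.

For each path, $g_1,\dots,g_T,h_T$ form a partition as in (\ref{ims}). By induction, the sum of their squared gradients equals $\sum_kh_{k-1}^2|\nabla\vartheta_{y_k}|^2$. For any electron configuration and any $y_{k-1}$, the conditional probability of $n_2(y_k)\ge1$ is at most $C$ times that of $n_1(y_k)\ge1$. Indeed, take a maximal set of electrons at mutual distances greater than $2$. Their unit balls are disjoint, and their balls of radius $4$ cover $\{n_2\ge1\}$. Moreover $\int_{B_4(x)}p\le C\int_{B_1(x)}p$ for all $x$. Hence
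\[
\mathbb E\sum_kh_{k-1}^2|\nabla\vartheta_{y_k}|^2\le CP,\qquad P:=\mathbb E\sum_{k=1}^Tg_k^2\in[0,1].
\]
Take the expectation of (\ref{walk}) in a normalized admissible $\Psi$. Apply (\ref{near}) to each $g_k\Psi$, noting that $\tau\le Cn_2$, and sum by (\ref{ims}). This yields
\[
\av{\Phi(y)}\ge(\mu-C\Lambda)\av P-C\Lambda\av{H-\cE_N}-o(1)\qquad(T\to\infty).
\]
Together with (\ref{plus}), this proves the remaining assertions. \hfill$\Box$
\\[2mm]
{\bf Proof of Proposition \ref{apriori}} Put $I_N=\cE_{N-1}-\cE_N$. Suppose that $I_{N_0}>0$ for some $N_0>Z$. In a bounded container $\cE_N\to\infty$, so there is a first $N\ge N_0$ with $I_{N+1}\le I_N$. It satisfies $I_N\ge I_{N_0}$. Lemma A2 applies to this $N$ with $\mu=I_N$ and $\beta=0$. The total charge is negative, so $\av\Phi$ is negative far away. Hence $\mu\le C$. Thus $I_N\le C$ for all $N>Z$.

Next suppose that $\beta=-\min_{1\le N\le Z}I_N$ is positive, with the minimum attained at $N$. Lemma A2 applies to $N-1$ electrons, with this $\beta$ and $\mu=0$. In a minimizer, Lemma A1 then gives
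\[
\av{\Phi(x)}\le-\beta+C\eps^{-2}+C\eps(1+\beta)\qquad(x\in\Sigma,\ 0<\eps\le a).
\]
Fix $\eps$ small. Unless $\beta\le C$, we get $\av\Phi\le0$ on $\Sigma$, and so everywhere by the maximum principle. This is impossible, because the total charge is positive. Thus $I_N\ge-C$ for $N\le Z$.

The two bounds give $\cE_N\ge\cE_Z-C|N-Z|$. Hence Lemma A2 applies to $N=Z$ with $\mu=C$ and $\beta=2C$. \hfill$\Box$

\section*{References}
{\parindent0pt\parskip2mm\small
[ABH20] I. Anapolitanos, M. Badalyan, D. Hundertmark, On the van der Waals interaction between a molecule and a half-infinite plate, preprint, 2020

[AS17] I. Anapolitanos, I. M. Sigal, Long-range behavior of the van der Waals force, Comm. Pure Appl. Math. 70, 1633--1671, 2017

[BH16] F. G. S. L. Brand\~ao, A. W. Harrow, Product-state approximations to quantum states, Commun. Math. Phys. 342, 47--80, 2016

[BL12] X. Blanc, M. Lewin, Existence of the thermodynamic limit for disordered quantum Coulomb systems, J. Math. Phys. 53, 095209, 2012

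[BM08] P. R. Buenzli, Ph. A. Martin, Microscopic theory of the Casimir force at thermal equilibrium: large-separation asymptotics, Phys. Rev. E 77, 011114, 2008

[CF09] S. Capet, G. Friesecke, Minimum energy configurations of classical charges: Large $N$ asymptotics, arXiv preprint, 2009

[CH25] A. Cohen, F. Hern\'andez, A simple bound on fluctuations in the 3D Coulomb gas, arXiv:2510.27129

[De34] B. Derjaguin, Untersuchungen \"uber die Reibung und Adh\"asion IV, Kolloid-Z. 69, 155--164, 1934

[DWR06] J. F. Dobson, A. White, A. Rubio, Asymptotics of the dispersion interaction: analytic benchmarks for van der Waals energy functionals, Phys. Rev. Lett. 96, 073201, 2006

[Fe85] C. Fefferman, The thermodynamic limit for a crystal, Commun. Math. Phys. 98, 289--311, 1985

[Ha37] H. C. Hamaker, The London--van der Waals attraction between spherical particles, Physica 4, 1058--1072, 1937

[HLS09] C. Hainzl, M. Lewin, J. P. Solovej, The thermodynamic limit of quantum Coulomb systems. Part II, Adv. Math. 221, 488--546, 2009

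[Le01] M. Ledoux, The concentration of measure phenomenon, American Mathematical Society, 2001

[Li56] E. M. Lifshitz, The theory of molecular attractive forces between solids, Sov. Phys. JETP 2, 73--83, 1956

[Lie84] E. H. Lieb, Bound on the maximum negative ionization of atoms and molecules, Phys. Rev. A 29, 3018--3028, 1984

[LT86] E. H. Lieb, W. Thirring, Universal nature of van der Waals forces for Coulomb systems, Phys. Rev. A 34, 40--46, 1986

[MS80] J. D. Morgan III, B. Simon, Behavior of molecular potential energy curves for large nuclear separations, Int. J. Quantum Chem. 17, 1143--1166, 1980

[Op26] OpenAI, Uniform excess charge for Coulomb molecules and the outer radius of neutral atoms, preprint, github.com/openai/math, 2026

[PS91] L. Pitaevskii, S. Stringari, Uncertainty principle, quantum fluctuations, and broken symmetries, J. Low Temp. Phys. 85, 377--388, 1991

[Th25] E. Thoma, A maximum principle for the Coulomb gas: microscopic density bounds, confinement estimates, and high temperature limits, arXiv:2501.02733
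\par}
\end{document}
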